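\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{deffo}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Localization without independence]{Localization without independence for non-stationary Schr\"odinger operators on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove localization near the lower spectral edge for Schr\"odinger operators on $\Z^d$, $d\geq2$, with a non-negative random potential that need not be independent, stationary, mixing or regular. It suffices that the law of the potential at each site, conditioned on all other sites, is uniformly anti-concentrated and has a uniformly bounded fractional moment. The eigenfunction correlator decays almost exponentially in expectation. Under one more condition, automatic for independent potentials, the interval of localization contains the bottom of the essential spectrum. Examples include potentials given by an arbitrary Gibbs state of the Ising model at any positive temperature.
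\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $d\geq 2$ and consider on $\ell^2(\Z^d)$ the operator
\[ H=-\Delta+V,\qquad [\Delta\psi](x)=\sum_{y\sim x}(\psi(y)-\psi(x)). \]
For $d=2$, Hurtado \cite{H1} proved localization in an interval $[0,\delta]$ when the $V_n\geq0$ are independent, uniformly bounded and of uniformly positive variance. Our main purpose is to remove the independence.

Let $V=(V_n)_{n\in\Z^d}$ be any random field with values in $[0,\infty)$, and let $\mu_n$ be the regular conditional law of $V_n$ given $(V_x)_{x\neq n}$. We assume that there are constants $\gamma,\rho,\alpha\in(0,1]$ and $M\geq1$ such that almost surely, for all $n$:
\begin{enumerate}[label=(\Roman*)]
\item $\mu_n\big((t-\gamma,t+\gamma)\big)\leq1-\rho$ for every $t\in\R$;
\item $\int v^\alpha\,d\mu_n(v)\leq M$.
\end{enumerate}
The potentials of \cite{H1} satisfy these conditions, by \cite[Section 2]{H1}.

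\begin{deffo}
Given $E_0\in\R$, the eigenfunction correlator is
\[ Q(x,y)=\sup_{|g|\leq1}\big|\langle\delta_x,g(H)\chi_{(-\infty,E_0)}(H)\delta_y\rangle\big|, \]
the supremum being over Borel functions. We say that $H$ is \emph{localized below $E_0$} if:
\begin{enumerate}[label=(\alph*)]
\item almost surely, the spectrum in $(-\infty,E_0)$ is pure point, with exponentially decaying eigenfunctions;
\item there is $C<\infty$ such that for all $x,y\in\Z^d$,
\[ \E\, Q(x,y)\leq C\exp\Big(-\frac{|x-y|}{(\log(2+|x-y|))^{10d+24}}\Big). \]
\end{enumerate}
\end{deffo}

Since $Q\leq1$, property (b) and Minkowski's inequality give strong dynamical localization of every order, uniformly in the starting point:
\[ \sup_x\E\Big[\sup_{t\in\R}\big\|\langle X-x\rangle^{s_1}e^{-itH}\chi_{(-\infty,E_0)}(H)\delta_x\big\|^{s_2}\Big]<\infty\qquad\text{for all }s_1,s_2>0. \]

\begin{thm}\label{main}
There is $\delta>0$, depending only on $d,\gamma,\rho,\alpha,M$, such that $H$ is localized below $\delta$ whenever $V$ satisfies \textup{(I)} and \textup{(II)}.
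\end{thm}

Like the theorem of \cite{H1}, this says nothing if the spectrum lies above $\delta$. We can follow the actual edge if the conditional laws have a common lower quantile, in the following sense.
\begin{enumerate}[label=(\Roman*),start=3]
\item For every $\ve>0$ there are $c>0$ and deterministic numbers $a_n\geq0$ such that almost surely $\mu_n([0,a_n))\leq\ve$ and $\mu_n([0,a_n])\geq c$ for all $n$.
\end{enumerate}
Every independent potential satisfies (III): take $a_n$ to be the $\ve$-quantile of $V_n$.

\begin{thm}\label{edge}
Let $V$ satisfy \textup{(I)}, \textup{(II)} and \textup{(III)}, and let $\delta$ be as above. There is a deterministic $E_0$ such that $H$ is localized below $E_0$ and, almost surely,
\[ \inf\sigma_{\mathrm{ess}}(H)\leq E_0-\delta. \]
\end{thm}

Some conditional hypothesis is needed here. In Appendix \ref{app} we exhibit a bounded stationary potential with positive variance and finite range of dependence for which the conclusion of Theorem \ref{edge} fails.

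The results fall short of the best conceivable ones in several ways. The decay in (b) misses a pure exponential by a power of a logarithm. We do not remove the moment condition (II), and we do not know whether (III) can be dropped from Theorem \ref{edge}. We say nothing about the interior of the spectrum.

\subsection{Background}
For regular noise, localization at spectral edges goes back to the multiscale analysis (MSA) of Fr\"ohlich and Spencer \cite{FS}. It has long been known in that setting that independence can be traded for conditional assumptions \cite{DK,AM}. Those works require regular conditional laws, and so exclude discrete fields. Theorem \ref{main} is a counterpart of their results for singular noise.

For singular noise in one dimension, see \cite{CKM} for i.i.d.\ potentials and \cite{GK} for non-stationary ones. In higher dimensions, Bourgain and Kenig \cite{BK} treated the continuum Bernoulli model. The lattice model was treated by Ding and Smart \cite{DS} for $d=2$, by Li and Zhang \cite{LZ} for $d=3$, and recently by Li, Liu and Zhang \cite{LLZ} in every dimension. These lattice results concern bounded i.i.d.\ potentials. Hurtado \cite{H1,H2} removed the identical distribution for $d=2,3$, on an interval $[0,\delta]$ that may miss the spectrum. The dynamical bounds in \cite{H1,H2,LLZ} are for small exponents $s_2$.

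All of these multidimensional proofs combine unique continuation with a Sperner-type bound, which says that an antichain in $\{0,1\}^N$ has probability $O(N^{-1/2})$. Such bounds are false under (I). For even $N$, the law proportional to $\exp(-|\sum_n\xi_n-N/2|)$ has all single-site conditional probabilities at least $1/(1+e)$, yet it gives the middle layer probability more than $2/5$. A different mechanism is therefore needed.

\subsection{Strategy and organization of the paper}
We reveal the potential in concentric shells and keep track of one integer: the dimension of the space of solutions of $H\psi=E\psi$ that are smaller on the current shell than on the previous one. When it is zero, every solution grows outward. It can increase only at defects from the previous scale. When it is positive, we find a \emph{small} set of sites, known before the next shell is revealed, such that changing the potential at one of them lowers the dimension or creates a defect. This uses only (I). The resulting success probability is small, but there are many shells.

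Splitting resonances by rank one perturbations at growing distances is an idea of Imbrie \cite{Im}, who treated i.i.d.\ potentials with many values at large disorder. The dimension count resembles corank arguments for random matrices \cite{CTV}, and the one-site modification is the finite energy argument of percolation theory. The only form of unique continuation we use is the elementary cone property, as in \cite{Im,DS,LZ}. The initial scale estimate uses ground state lifting as in Elgart and Klein \cite{EK}. Earlier derivations of variable-energy from fixed-energy estimates are in \cite{ETV,Ch}.

Section \ref{prelim} contains examples and definitions. Section \ref{count} sets up the dimension count, and Section \ref{anti} proves the key lemma. The MSA is carried out in Section \ref{msa}, and the two theorems are deduced in Section \ref{loc}.

\section{Preliminaries}\label{prelim}

We begin with two classes of potentials to which Theorem \ref{edge} applies.

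\begin{ex}
Let the $V_n\geq0$ be independent and uniformly anti-concentrated, with $\sup_n\E V_n^\alpha<\infty$. No relation between their essential infima is needed. This covers the checkerboard of $\mathrm{Ber}(1/2)$ and $1+\mathrm{Ber}(1/2)$ variables left open in \cite{H2}.
\end{ex}

\begin{ex}
Let $\sigma$ be distributed according to any Gibbs state, at any positive temperature, of an Ising model with $\sup_n(|h_n|+\sum_x|J_{nx}|)<\infty$. Critical states and states with interfaces are allowed. Put $V_n=a_n+\lambda 1_{\{\sigma_n=1\}}$, where $\lambda>0$ and $a\geq0$ is any bounded sequence. Each spin value has conditional probability bounded below, so (I)--(III) hold.
\end{ex}

We write $|x|$ for the sup norm, $\Lambda_L(x)=\{y:|y-x|\leq L\}$ and $\Lambda_L=\Lambda_L(0)$. The Dirichlet restriction of $H$ to $\Lambda$ is $H_\Lambda$. Unless stated otherwise, constants and the word ``large'' depend only on $d,\gamma,\rho,\alpha,M$.

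Let $\cT_D$ be the $\sigma$-algebra generated by the potential outside $D$, and $\cT_n=\cT_{\{n\}}$. Suppose that $D_1,\dots,D_k$ are disjoint, and that $f_i\geq0$ depends only on $V|_{D_i}$ and satisfies $\E[f_i|\cT_{D_i}]\leq c_i$. Successive conditioning gives
\begin{equation}\label{product}
\E\prod_if_i\leq\prod_ic_i .
\end{equation}
The same holds with both inequalities reversed.

A number $\ve\in(0,1/2]$ will be chosen in Proposition \ref{initial}. We fix a deterministic sequence $a\geq0$ such that almost surely
\begin{equation}\label{quantile}
\mu_n([0,a_n))\leq\ve\qquad\text{for all }n.
\end{equation}
The choice $a=0$ is always possible. By (II) and Markov's inequality, $a_n\leq M_0:=(2M)^{1/\alpha}$. All energies $E$ will lie in $[-1,2d+M_0+1]$, and we put $C_0=6d+M_0+2$, so that $C_0\geq4d+|E|+1$.

\begin{deffo}
A probability law for the potential on a finite set $\Lambda$ is \emph{admissible} if its single-site conditional laws almost surely satisfy (I), (II) and \eqref{quantile}.
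\end{deffo}

Almost surely, the conditional law of $V|_\Lambda$ given $\cT_\Lambda$ is admissible, because its single-site conditional laws are the $\mu_n$. In the same way, conditioning an admissible law on some of the sites almost surely gives an admissible law on the others. This stability will replace independence.

A \emph{solution on $A$} is a real function $\psi$ with $(H-E)\psi=0$ at every site of $A$.

\begin{deffo}
A site $x$ is \emph{$(L,m)$-good} at energy $E$ if every solution on $\Lambda_{L-1}(x)$ that does not vanish identically on $\Lambda_L(x)$ satisfies
\[ |\psi(x)|<e^{-mL}\|\psi\|_{\ell^2(\Lambda_L(x))}. \]
Otherwise $x$ is \emph{bad}. We let $p_E(x,L,m)$ be the supremum, over admissible laws on $\Lambda_L(x)$, of the probability that $x$ is bad.
\end{deffo}

Note that $p_E(x,L,m)$ is non-decreasing in $m$. We need two standard deterministic facts.

\begin{lem}\label{cauchy}
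Suppose $V\leq K$ on $\Lambda_{L-1}(x)$. For every $f$ on $\Lambda_{L-1}(x)$ there is $\chi$ on $\Lambda_L(x)$ with $(H-E)\chi=f$ on $\Lambda_{L-1}(x)$ and $\max|\chi|\leq(C_0+K)^{2L}\max|f|$.
\end{lem}
\begin{proof}
Put $\chi=0$ outside $\Lambda_{L-1}(x)+e_1$. Solve the equation at $y\in\Lambda_{L-1}(x)$ for $\chi(y+e_1)$, in order of increasing $y_1$. Each of the $2L-1$ layers multiplies the bound by at most $C_0+K$.
\end{proof}

\begin{lem}[Cone property]\label{cone}
Let $|x|=r$ and let $\psi$ be a solution on $\Lambda_{r+1}$. There are sites $y,x'$ with $|y|=r+1$ and $|x'|\in\{r+1,r+2\}$ such that $|\psi(x)|\leq(C_0+V_y)|\psi(x')|$.
\end{lem}
\begin{proof}
By symmetry assume $x_1=r$, and put $y=x+e_1$. The equation at $y$ expresses $\psi(x)$ through the values at $y$ and at the other neighbors of $y$. All these sites have norm $r+1$ or $r+2$.
\end{proof}

\section{Counting decaying solutions}\label{count}

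Put $b=5d+11$. In this section and the next we fix $E$, a large integer $\ell$, a rate $m$ and an integer $L$ with
\begin{equation}\label{scales}
\ell^{-1/4}\leq m\leq1,\qquad \ell^{2b}\leq L\leq e^{\sqrt\ell}.
\end{equation}
Define $m'$ by $e^{-m'\ell}=|\Lambda_\ell|^{1/2}e^{-m\ell}$, and set
\[ T=e^{\ell^3},\qquad u=\ell^4,\qquad w=\ell^5,\qquad \theta=|\Lambda_L|^{1/2}e^{-m'(w-\ell)}. \]
Since $\ell$ is large, we have $m'\geq m-\ell^{-9/10}\geq m/2$, and
\begin{equation}\label{sizes}
C_0\leq e^\ell,\qquad 2|\Lambda_L|\leq e^\ell,\qquad e^{-m'(u-\ell)}\leq T^{-100},\qquad\theta\leq T^{-100}.
\end{equation}

\begin{deffo}
A site $y$ is \emph{regular} if it is $(\ell,m)$-good and $V\leq e^\ell$ on $\Lambda_\ell(y)$. Otherwise it is a \emph{defect}.
\end{deffo}

\begin{lem}\label{maxp}
Let $A$ be finite, and let $\psi$ be a real function vanishing at all defects in $A$. Suppose $|(H-E)\psi|\leq f$ at all sites within distance $\ell-1$ of $A$. Let $\partial A$ be the set of sites outside $A$ within distance $\ell$ of $A$. Then for $y\in A$,
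\[ |\psi(y)|\leq Tf+\max_{z\in\partial A}e^{-m'|y-z|}|\psi(z)|. \]
\end{lem}
\begin{proof}
Let $y\in A$ be regular. By Lemma \ref{cauchy} there is $\chi$ with $|\chi|\leq(2e^\ell)^{2\ell}f$ such that $\psi-\chi$ is a solution on $\Lambda_{\ell-1}(y)$. Since $y$ is good,
\[ |\psi(y)|\leq\tfrac12Tf+e^{-m'\ell}\max_{\Lambda_\ell(y)}|\psi|. \]
This also holds at the defects in $A$, where $\psi$ vanishes. Iterate the inequality, moving each time to a maximizing site, and stop on leaving $A$. The source terms add up to at most $Tf$, since $e^{-m'\ell}\leq1/2$. Reaching $z\in\partial A$ takes at least $|y-z|/\ell$ steps. If we never leave $A$, the remainder tends to zero.
\end{proof}

Let $J=\lfloor L/w\rfloor$. For $0\leq j\leq J$ define
\[ S_j=\{y:jw-\ell<|y|\leq jw\},\qquad \|\psi\|_j=\|\psi\|_{\ell^2(S_j)}. \]
In particular $S_0=\{0\}$. For $1\leq j<J$ put
\[ A_j=\{y:(j-1)w<|y|\leq(j+1)w-\ell\}, \]
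and let $\beta_j$ be the number of defects in $A_j$. Then $S_j\subset A_j$ and $\partial A_j=S_{j-1}\cup S_{j+1}$. If $\psi$ and $f$ are as in Lemma \ref{maxp} with $A=A_j$, we obtain
\begin{equation}\label{convex}
\|\psi\|_j\leq e^\ell Tf+\theta\big(\|\psi\|_{j-1}+\|\psi\|_{j+1}\big).
\end{equation}

\begin{deffo}
For $1\leq j\leq J$, let $\cU_j$ be the space of functions on $\Lambda_{jw}$ that are solutions on $\Lambda_{jw-1}$. A subspace of $\cU_j$ is \emph{decaying} if all its non-zero elements satisfy $\|\psi\|_j<\|\psi\|_{j-1}$. Let $k_j$ be the largest dimension of a decaying subspace of $\cU_j$.
\end{deffo}

Thus $k_j$ is the negative index of a quadratic form. It is a measurable function of the potential on $\Lambda_{jw}$.

\begin{lem}\label{det}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item $k_1\leq1$, and $k_{j+1}\leq k_j+\beta_j$ for $1\leq j<J$.
\item If $1\leq j<J$ and $k_j=\beta_j=0$, then $\|\psi\|_{j+1}\geq e^{m'w-2\ell}\|\psi\|_j$ for all $\psi\in\cU_{j+1}$.
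\item For $0\leq j<J$ and all $\psi\in\cU_{j+1}$ we have $\|\psi\|_{j+1}\geq e^{-2w\ell-X_j}\|\psi\|_j$, where $X_j\geq0$ and
\[ \sum_jX_j\leq X:=\sum_{y\in\Lambda_L}\log^+(e^{-\ell}V_y). \]
\end{enumerate}
\end{lem}
\begin{proof}
(i) The map $\psi\mapsto\psi(0)$ is injective on a decaying subspace of $\cU_1$, so $k_1\leq1$. Now take a decaying subspace of $\cU_{j+1}$ of dimension $k_{j+1}$. Its elements vanishing at the defects in $A_j$ form a subspace of dimension at least $k_{j+1}-\beta_j$. For a non-zero $\psi$ in this subspace, \eqref{convex} and $\|\psi\|_{j+1}<\|\psi\|_j$ give
\begin{equation}\label{strong}
0<\|\psi\|_j\leq2\theta\|\psi\|_{j-1}.
\end{equation}
So restriction maps it injectively onto a decaying subspace of $\cU_j$.

(ii) Since $k_j=0$ we have $\|\psi\|_{j-1}\leq\|\psi\|_j$. Then \eqref{convex} gives $\|\psi\|_j\leq2\theta\|\psi\|_{j+1}$, and $2\theta\leq e^{2\ell-m'w}$.

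(iii) Start at a site of $S_j$ where $|\psi|\geq|\Lambda_L|^{-1/2}\|\psi\|_j$, and apply Lemma \ref{cone} until $S_{j+1}$ is reached. This takes at most $w$ steps. The sites $y$ used are distinct and satisfy $jw-\ell+1<|y|\leq(j+1)w-\ell+1$. Each costs a factor
\[ C_0+V_y\leq2e^\ell\exp\log^+(e^{-\ell}V_y). \]
Let $X_j$ be the part of the sum $X$ coming from this range of $|y|$. The ranges are disjoint for different $j$.
\end{proof}

\section{Anti-concentration estimate}\label{anti}

The following key lemma takes the place of a Wegner estimate.

\begin{lem}\label{key}
Let the potential on $\Lambda_L$ have an admissible law. Let $1\leq j<J$ and $D=\Lambda_{(j+1)w}\setminus\Lambda_{jw}$. Almost surely on the event $\{k_j\geq1\}$,
\[ \P[\,k_{j+1}<k_j\ \text{ or }\ \beta_j>0\mid\cT_D]\geq q:=\ell^{-4d-1}. \]
\end{lem}

\begin{proof}
Fix the potential outside $D$. This fixes the space $\cU_j$ and the number $k=k_j\geq1$. Let $\cS$ be the set of configurations on $D$ for which $\beta_j=0$ and $k_{j+1}\geq k$. We must bound the conditional probability of $\cS^c$ from below, and may assume $\cS\neq\varnothing$.

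Every $V\in\cS$ is at most $e^\ell$ on $A_j\cup\partial A_j$. For each $V\in\cS$ choose a decaying subspace $\cV(V)\subset\cU_{j+1}$ of dimension $k$. Its non-zero elements satisfy \eqref{strong}. Put $r=jw+\lfloor w/2\rfloor$. Lemma \ref{maxp} applied to $A_j\setminus\Lambda_{jw}$ shows that every $\psi\in\cV(V)$ satisfies
\begin{equation}\label{outside}
|\psi|\leq\|\psi\|_j\ \text{ on }D,\qquad |\psi(y)|\leq T^{-100}\|\psi\|_j\ \text{ if }|y|\in\{r,r+1\}.
\end{equation}

We first show that decaying solutions for two configurations in $\cS$ can be matched, up to the local effect of the change of potential.

\begin{claim}\label{compare}
Let $V,V'\in\cS$, and let $\psi\in\cV(V)$ with $\|\psi\|_j=1$. There is $\psi'\in\cV(V')$ with $\|\psi'\|_j\leq T^2$ such that, whenever $jw<|y|\leq jw+2u$,
\[ |\psi(y)-\psi'(y)|\leq T^2\max\{|\psi'(z)|:z\in\Lambda_u(y),\ V_z\neq V'_z\}+T^{-90}. \]
(The maximum of the empty set is $0$.)
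\end{claim}

Choose $\psi'\in\cV(V')$ so that $\chi=\psi-\psi'$ is orthogonal to $\cV(V')$ in $\ell^2(S_{j-1})$. The restrictions of $\chi$ and of $\cV(V')$ to $\Lambda_{jw}$ lie in $\cU_j$. We assert that
\begin{equation}\label{inner}
\|\chi\|_{j-1}\leq2\|\chi\|_j.
\end{equation}
If not, then \eqref{strong} and orthogonality give, for all $\varphi\in\cV(V')$ and $t\in\R$,
\[ \|\varphi+t\chi\|_j\leq\tfrac12\big(\|\varphi\|_{j-1}+|t|\,\|\chi\|_{j-1}\big)\leq\tfrac1{\sqrt2}\|\varphi+t\chi\|_{j-1}. \]
The right side is positive unless $\varphi=0$ and $t=0$. So $\cU_j$ would have a decaying subspace of dimension $k+1$, contrary to the definition of $k$.

Write $H,H'$ for the operators with potentials $V,V'$. On $\Lambda_{(j+1)w-1}$,
\begin{equation}\label{sources}
(H'-E)\chi=(V'-V)\psi,\qquad (H-E)\chi=(V'-V)\psi'.
\end{equation}
The first source is supported in $D$, so by \eqref{outside} it is at most $e^\ell$ in absolute value. Moreover,
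\[ \|\chi\|_{j+1}\leq\|\psi\|_j+\|\psi'\|_j\leq2+\|\chi\|_j. \]
Inserting this and \eqref{inner} into \eqref{convex} for $H'$, we get
\[ \|\chi\|_j\leq e^{2\ell}T+\theta(2+3\|\chi\|_j). \]
Hence $\|\chi\|_j\leq T^2/3$, and each of $\|\psi'\|_j$, $\|\chi\|_{j-1}$, $\|\chi\|_{j+1}$ is at most $T^2$. Lemma \ref{maxp} for $H'$ now gives $|\chi|\leq2T^2$ on $A_j$.

Finally, $\Lambda_u(y)\subset A_j$. Apply Lemma \ref{maxp} for $H$ on $\Lambda_{u-\ell}(y)$, using the second identity in \eqref{sources}. The source term is at most $Te^\ell$ times the maximum in the claim, and the boundary term is at most $2T^2T^{-100}$. This proves Claim \ref{compare}.

Next we locate, simultaneously for all configurations in $\cS$, a site where some decaying solution is not too small.

\begin{claim}\label{witness}
There is $Y\subset D\cap\Lambda_{jw+2u}$ with $|Y|\leq(2u+1)^d$ and the following property. For every $V\in\cS$ there are $y\in Y$ and $\psi\in\cV(V)$ with $\|\psi\|_j=1$ and $|\psi(y)|\geq T^{-6}$.
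\end{claim}

Fix one configuration $V^\circ\in\cS$ and one $\psi^\circ\in\cV(V^\circ)$ with $\|\psi^\circ\|_j=1$. Start at a site of $S_j$ where $|\psi^\circ|$ is largest, and apply Lemma \ref{cone} at most $\ell$ times. We reach a site $y^\circ$ with
\[ jw<|y^\circ|\leq jw+2,\qquad|\psi^\circ(y^\circ)|\geq|\Lambda_L|^{-1/2}(2e^\ell)^{-\ell}\geq T^{-1}. \]
Put $Y=D\cap\Lambda_u(y^\circ)$. For $V\in\cS$, Claim \ref{compare} applied to the pair $(V^\circ,V)$ gives $\psi\in\cV(V)$ with $\|\psi\|_j\leq T^2$ and
\[ T^{-1}-T^{-90}\leq(1+T^2)\max_Y|\psi|. \]
Thus $\max_Y|\psi|\geq T^{-4}$, and normalizing $\psi$ proves Claim \ref{witness}.

\begin{claim}\label{flip}
Let $V,y,\psi$ be as in Claim \ref{witness}. If $V'\in\cS$ differs from $V$ only at $y$, then $|V'_y-V_y|<\gamma$.
\end{claim}

Claim \ref{compare} gives $\psi'\in\cV(V')$ with $\|\psi'\|_j\leq T^2$ and $T^{-6}-T^{-90}\leq(1+T^2)|\psi'(y)|$. Hence $|\psi'(y)|\geq T^{-9}$. Sum the identity $\psi'(H-E)\psi-\psi(H'-E)\psi'=0$ over $\Lambda_r$. The hopping terms inside $\Lambda_r$ cancel, leaving
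\[ (V_y-V'_y)\psi(y)\psi'(y)=\sum_{\substack{x\in\Lambda_r,\ z\notin\Lambda_r\\ x\sim z}}\big(\psi'(x)\psi(z)-\psi(x)\psi'(z)\big). \]
By \eqref{outside}, the right side is at most $4d|\Lambda_L|T^{-198}$ in absolute value. Since $|\psi(y)\psi'(y)|\geq T^{-15}$, we get $|V_y-V'_y|\leq T^{-150}<\gamma$. This proves Claim \ref{flip}.

We can now finish, working under the conditional law on $D$, which is admissible. By the last two claims, each $V\in\cS$ has a site $y\in Y$ at which every change of size at least $\gamma$ leads out of $\cS$. Condition (I) with $t=V_y$ gives $\P[\cS^c|\cT_y]\geq\rho$ at that configuration. Therefore, almost surely,
\[ 1_\cS\leq\rho^{-1}\sum_{y\in Y}\P[\cS^c|\cT_y]. \]
The set $Y$ does not depend on the configuration on $D$. Taking expectations gives $\P[\cS]\leq\rho^{-1}|Y|\,\P[\cS^c]$, so that $\P[\cS^c]\geq\rho/(\rho+|Y|)\geq q$.
\end{proof}

\section{Multiscale analysis}\label{msa}

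\subsection{The inductive step}
Nothing in this step depends on $\ve$ or $a$, or on $E$ being near an edge.

\begin{prop}\label{step}
Let $\ell$ be large and let $m,L$ satisfy \eqref{scales}. Suppose that $p_E(y,\ell,m)\leq1/|\Lambda_L|$ for all but at most $\ell^{d+1}$ sites $y\in\Lambda_L(x)$. Then
\[ p_E(x,L,m-\ell^{-3/4})\leq\exp(-L/\ell^b). \]
\end{prop}

\begin{proof}
Translate so that $x=0$, fix an admissible law on $\Lambda_L$, and put $K=2L/\ell^b\geq2\ell^b$. We bound three random quantities.

\emph{The number of defects.} Let $B$ be the number of defects in $\Lambda_{L-\ell}$. If $y\in\Lambda_{L-\ell}$ is not one of the exceptional sites, then by (II)
\[ \P[y\text{ is a defect}\mid\cT_{\Lambda_\ell(y)}]\leq|\Lambda_L|^{-1}+|\Lambda_\ell|Me^{-\alpha\ell}\leq2|\Lambda_L|^{-1}. \]
Split these sites into residue classes modulo $2\ell+1$. Within one class the cubes $\Lambda_\ell(y)$ are disjoint, so by \eqref{product} the number $B'$ of defects in the class satisfies $\E e^{B'}\leq e^4$. Outside an event of probability $(2\ell+1)^de^{4-K}$ we therefore have
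\begin{equation}\label{B}
B\leq\ell^{d+1}+(2\ell+1)^dK\leq\ell^{d+1}K.
\end{equation}

\emph{Large values of the potential.} By (II) and \eqref{product}, the sum $X$ in Lemma \ref{det} satisfies $\E e^{\alpha X}\leq(1+Me^{-\alpha\ell})^{|\Lambda_L|}\leq2$. Outside an event of probability $2e^{-K}$,
\begin{equation}\label{X}
X\leq K/\alpha.
\end{equation}

\emph{The number of shells carrying decaying solutions.} Let $Z$ be the number of $j\in[1,J)$ with $k_j\geq1$. Let $Z'$ be the number of those $j$ for which, in addition, $k_{j+1}<k_j$ or $\beta_j>0$. The latter event depends only on the potential in $\Lambda_{(j+1)w}$. Reveal the cubes $\Lambda_{jw}$ in order. By Lemma \ref{key} and the inequality $1-q(1-e^{-1})\leq e^{-q/2}$, we obtain
\[ \E\exp(qZ/2-Z')\leq1. \]
Outside an event of probability $e^{-K}$, then,
\begin{equation}\label{Z}
Z\leq2(Z'+K)/q.
\end{equation}

The three exceptional events have total probability at most $e^{-K/2}=\exp(-L/\ell^b)$. It remains to show that \eqref{B}, \eqref{X} and \eqref{Z} force $0$ to be good.

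Each site lies in at most two of the sets $A_j$, so $\sum_j\beta_j\leq2B$. By Lemma \ref{det}(i), the non-negative integers $k_j$ can decrease at most $1+2B$ times. Hence $Z'\leq1+4B$. Let $N$ be the number of $j\in[0,J)$ to which Lemma \ref{det}(ii) does not apply. By \eqref{B} and \eqref{Z},
\[ N\leq1+Z+2B\leq\ell^{5d+3}K. \]
Let $\psi$ be any solution on $\Lambda_{L-1}$. Use Lemma \ref{det}(iii) at these $N$ steps and Lemma \ref{det}(ii) at the others:
\[ \|\psi\|_J\geq|\psi(0)|\exp\big(J(m'w-2\ell)-3w\ell N-X\big). \]
Here $3w\ell N+X\leq4\ell^{5d+9}K=8L/\ell^2$ and $J(m'w-2\ell)\geq m'L-w-2L/\ell^4$. Thus
\[ \|\psi\|_{\ell^2(\Lambda_L)}\geq e^{(m'-1/\ell)L}|\psi(0)|. \]
Since $m'-1/\ell>m-\ell^{-3/4}$, the proof is complete.
\end{proof}

\subsection{The initial scales}
Put $A_0=3bd$. Given an integer $L_0$, let $L_1=L_0^{2b}$ and
\[ E_a=\liminf_{|x|\to\infty}\ \min\sigma\big((-\Delta+a)_{\Lambda_{L_1}(x)}\big)\in[0,2d+M_0]. \]
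We use the Combes--Thomas estimate in the following form \cite[Section 11]{Ki}. There is $c_d\in(0,1]$ such that, for any potential and $0<\delta\leq1$, the bound $H_\Lambda-E\geq\delta$ implies
\[ |(H_\Lambda-E)^{-1}(x,y)|\leq2\delta^{-1}e^{-c_d\delta|x-y|}. \]

\begin{prop}\label{initial}
For large $L_0$ there are $\ve,\delta\in(0,1/2]$ and $m\in[L_0^{-1/4},1/2]$, independent of $a$, with the following property. For every $a$ satisfying \eqref{quantile} there is $R<\infty$ such that
\[ p_E(x,L,2m)\leq L^{-A_0}\qquad\text{if }|x|>R,\quad L_0\leq L\leq L_1,\quad -1\leq E\leq E_a+\delta. \]
\end{prop}

\begin{proof}
Let $\ve=L_1^{-A_0}/(2|\Lambda_{L_1}|)$, which is at most $\rho/2$ for large $L_0$. Let $s$ be the least positive integer with $(1-\rho/2)^{s^d}\leq\ve$. Then $s\leq C(\log L_0)^{1/d}$.

Put $\Lambda=\Lambda_{L-1}(x)$ and $G=\{n\in\Lambda:V_n\geq a_n+\gamma\}$. By (I) and \eqref{quantile}, $\P[n\in G|\cT_n]\geq\rho/2$ for $n\in\Lambda$. By \eqref{product} and a union bound, the following holds with probability at least $1-2|\Lambda|\ve\geq1-L^{-A_0}$: we have $V\geq a$ on $\Lambda$, and every cube of radius $s$ inside $\Lambda$ meets $G$. We work on this event.

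Let $\varphi>0$ be the normalized ground state of $(-\Delta+a+\gamma1_G)_\Lambda$. Its eigenvalue is non-negative, so the eigenvalue equation gives $\varphi(z)\leq C_0\varphi(y)$ for neighbors $y,z\in\Lambda$. Every site of $\Lambda$ is within distance $2s$ of $G$, and hence
\[ 1\leq(4s+1)^dC_0^{4ds}\|1_G\varphi\|^2. \]
Define $\delta$ by $3\delta=\gamma(4s+1)^{-d}C_0^{-4ds}$. Then
\[ \min\sigma(H_\Lambda)\geq\langle\varphi,(-\Delta+a+\gamma1_G)\varphi\rangle\geq\min\sigma\big((-\Delta+a)_\Lambda\big)+3\delta. \]
Since $\Lambda\subset\Lambda_{L_1}(x)$, the right side is at least $E_a+2\delta$ once $|x|$ exceeds some $R$. So $H_\Lambda-E\geq\delta$.

A solution on $\Lambda$ satisfies
\[ \psi(x)=\sum_{y\in\Lambda,\ z\notin\Lambda,\ z\sim y}(H_\Lambda-E)^{-1}(x,y)\psi(z), \]
and therefore $|\psi(x)|\leq CL^d\delta^{-1}e^{-c_d\delta L}\|\psi\|_{\ell^2(\Lambda_L(x))}$. Because $d\geq2$, we have $\delta=L_0^{-o(1)}$ as $L_0\to\infty$. So for large $L_0$ the number $m=c_d\delta/4$ is at least $L_0^{-1/4}$, and $x$ is $(L,2m)$-good.
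\end{proof}

\subsection{The induction}
Fix $L_0$ large enough for Propositions \ref{step} and \ref{initial} and for the inequalities below. This fixes $\ve,\delta,m$ in terms of $d,\gamma,\rho,\alpha,M$. Put $E_0=E_a+\delta$ and $I=[-1,E_0]$.

\begin{thm}\label{msathm}
For all $L$ beyond a threshold, which may depend on $a$, and for all $x\in\Z^d$ and $E\in I$,
\[ p_E(x,L,m)\leq p(L):=\exp\big(-L/(\log L)^{2b+1}\big). \]
\end{thm}

\begin{proof}
Let $m_L=m+L^{-1/2}$, so that $m_L\leq2m\leq1$ for $L\geq L_0$. We first show by induction that
\begin{equation}\label{induct}
p_E(x,L,m_L)\leq L^{-A_0}\qquad\text{for }L\geq L_0,\ |x|>R+2L.
\end{equation}
For $L\leq L_1$ this is Proposition \ref{initial}.

For $L>L_1$ take $\ell=\lfloor L^{1/(2b)}\rfloor\geq L_0$. Then \eqref{scales} holds with the rate $m_\ell$, and $\ell^{-A_0}\leq1/|\Lambda_L|$. Every $y\in\Lambda_L(x)$ has $|y|>R+2\ell$, and $m_\ell-\ell^{-3/4}\geq m_L$. Proposition \ref{step} gives
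\begin{equation}\label{stretch}
p_E(x,L,m_L)\leq e^{-\sqrt L}\qquad\text{for }L>L_1,\ |x|>R+2L,
\end{equation}
which closes the induction.

Now let $x$ be arbitrary, let $L$ be sufficiently large, and take $\ell=\lceil(\log|\Lambda_L|)^2\rceil>L_1$. Again \eqref{scales} holds with the rate $m_\ell$. By \eqref{stretch}, $p_E(y,\ell,m_\ell)\leq1/|\Lambda_L|$ unless $|y|\leq R+2\ell$, and there are at most $\ell^{d+1}$ such sites. One more application of Proposition \ref{step} gives the theorem.
\end{proof}

\section{Localization}\label{loc}

We first pass from one energy to all energies at once.

\begin{lem}\label{two}
If $L$ is beyond the threshold of Theorem \ref{msathm} and $|x-y|>2L$, then
\[ \P[\text{for some }E\in I,\text{ both $x$ and $y$ are $(L,m)$-bad}]\leq6|\Lambda_L|\,p(L). \]
\end{lem}
\begin{proof}
Let $\mathcal B_x$ be the set of $E\in I$ at which $x$ is bad. Let $F$ be the matrix of $H-E$, as a map from functions on $\Lambda_L(x)$ to functions on $\Lambda_{L-1}(x)$. It is onto by Lemma \ref{cauchy}, so the orthogonal projection onto its kernel is $\Pi=1-F^*(FF^*)^{-1}F$. The site $x$ is bad exactly when $\Pi(x,x)\geq e^{-2mL}$. After multiplication by $\det FF^*>0$, this is a polynomial inequality in $E$ of degree at most $2|\Lambda_L|$. Thus $\mathcal B_x$ is closed and has at most $3|\Lambda_L|$ components. The same holds for $\mathcal B_y$.

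If $\mathcal B_x\cap\mathcal B_y\neq\varnothing$, its least element is the left endpoint of a component of $\mathcal B_x$ or of $\mathcal B_y$. Condition on $\cT_{\Lambda_L(y)}$. The left endpoints for $\mathcal B_x$ are then fixed energies, and the law on $\Lambda_L(y)$ is admissible. So each of these endpoints lies in $\mathcal B_y$ with conditional probability at most $p(L)$. Exchanging $x$ and $y$ handles the other case.
\end{proof}

\begin{prop}\label{final}
If $V$ satisfies \textup{(I)}, \textup{(II)} and \eqref{quantile}, then $H$ is localized below $E_0=E_a+\delta$.
\end{prop}
\begin{proof}
Let $x,y$ be far apart and put $L=\lfloor(|x-y|-1)/2\rfloor$. Suppose the event in Lemma \ref{two} does not occur. Let $\Lambda$ be a cube containing $\Lambda_L(x)\cup\Lambda_L(y)$, and let $(\psi_i)$ be a real orthonormal eigenbasis of $H_\Lambda$ with eigenvalues $\lambda_i$. At each $\lambda_i\in I$, one of $x,y$ is good. By Cauchy--Schwarz,
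\begin{align*}
\sum_{\lambda_i\in I}|\psi_i(x)\psi_i(y)|&\leq e^{-mL}\sum_i\big(\|\psi_i\|_{\ell^2(\Lambda_L(x))}|\psi_i(y)|+|\psi_i(x)|\,\|\psi_i\|_{\ell^2(\Lambda_L(y))}\big)\\
&\leq2|\Lambda_L|^{1/2}e^{-mL}.
\end{align*}
As $\Lambda\uparrow\Z^d$, $H_\Lambda\to H$ in the strong resolvent sense. So the same bound holds for $|\langle\delta_x,g(H)\delta_y\rangle|$ whenever $|g|\leq1$ is continuous with compact support in $(-1,E_0)$. Since $H\geq0$, the supremum over such $g$ is $Q(x,y)$. As $Q\leq1$ always,
\[ \E\,Q(x,y)\leq2|\Lambda_L|^{1/2}e^{-mL}+6|\Lambda_L|\,p(L). \]
This gives (b), because $2b+2=10d+24$.

In particular, $\sum_yQ(x,y)^2<\infty$ almost surely for every $x$. By the RAGE theorem \cite[Section 7]{Ki}, the spectrum below $E_0$ is pure point.

By Lemma \ref{two} and Borel--Cantelli, almost surely the following holds for every $x$ and all but finitely many $y$: with $L$ as above, there is no $E\in I$ at which both $x$ and $y$ are bad. Let $\psi\in\ell^2$ be a real eigenfunction with eigenvalue in $I$, and pick $x$ with $\psi(x)\neq0$. Then $x$ is bad at this energy for all sufficiently large $L$. So all distant $y$ are good, and $|\psi(y)|\leq e^{-mL}\|\psi\|$. This proves (a).
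\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $a=0$ in Proposition \ref{final} and use $E_a\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{edge}]
Let $a$ and $c$ be given by (III) for the $\ve$ fixed above. By Proposition \ref{final}, it remains to show that $\inf\sigma_{\mathrm{ess}}(H)\leq E_a$ almost surely.

Let $t>E_a$. There are infinitely many disjoint, non-adjacent cubes $\Lambda$ of radius $L_1$ with $\min\sigma((-\Delta+a)_\Lambda)<t$. For each of them, (III) and successive conditioning give
\[ \P[V\leq a\text{ on }\Lambda\mid\cT_\Lambda]\geq c^{|\Lambda_{L_1}|}. \]
By \eqref{product} applied to the complementary events, almost surely $V\leq a$ on infinitely many of these cubes. Their ground states span an infinite-dimensional space on which the quadratic form of $H-t$ is negative. By the min-max principle, $\inf\sigma_{\mathrm{ess}}(H)\leq t$. Now let $t\downarrow E_a$ along a sequence.
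\end{proof}

\appendix
\section{Finite range dependence is not enough}\label{app}

The following example uses the classical ground state transformation.

\begin{prop}
Let $(\varphi(x))_{x\in\Z^d}$ be i.i.d.\ and uniform on $\{1,2\}$, and put $V_x=\sum_{y\sim x}\varphi(y)/\varphi(x)$. Then $V$ is bounded and stationary, with positive variance and finite range of dependence. For every realization, $\inf\sigma_{\mathrm{ess}}(H)=2d$, and $\sum_yQ(0,y)=\infty$ for every $E_0>2d$.
\end{prop}
\begin{proof}
The assertions about $V$ are clear. We have $H\varphi=2d\varphi$ pointwise, and for $f\in\ell^2$,
\[ \langle f,(H-2d)f\rangle=\sum_{\{x,y\}:\,x\sim y}\varphi(x)\varphi(y)\Big|\frac{f(x)}{\varphi(x)}-\frac{f(y)}{\varphi(y)}\Big|^2. \]
So $H\geq2d$, and $2d$ is not an eigenvalue. Testing with $f=\varphi1_{\Lambda_r}$ and letting $r\to\infty$ shows that $2d\in\sigma(H)$. Hence $2d$ is the bottom of the essential spectrum.

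The operator $H$ is bounded on $\ell^\infty$, so $e^{itH}\varphi=e^{2idt}\varphi$. Also $\sum_y|e^{itH}(0,y)|\leq C(1+|t|)^{d/2}$, by Cauchy--Schwarz for $|y|\leq C(1+|t|)$ and by the Taylor series for larger $|y|$. By Fourier inversion, every $g\in C_c^\infty(\R)$ with $g(2d)=1$ satisfies
\[ \varphi(0)=\sum_yg(H)(0,y)\varphi(y). \]
Take $0\leq g\leq1$ and let the support of $g$ shrink to $\{2d\}$. Each term tends to zero, since $2d$ is not an eigenvalue, and is eventually bounded by $2Q(0,y)$. If $\sum_yQ(0,y)$ were finite, dominated convergence would give $\varphi(0)=0$, which is false.
\end{proof}

\begin{thebibliography}{CKM}
\bibitem[AM]{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).
\bibitem[BK]{BK} J. Bourgain and C. Kenig, \emph{On localization in the continuous Anderson--Bernoulli model in higher dimension}, Invent. Math. 161 (2005).
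\bibitem[CKM]{CKM} R. Carmona, A. Klein and F. Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. 108 (1987).
\bibitem[Ch]{Ch} V. Chulaevsky, \emph{From fixed-energy localization analysis to dynamical localization: an elementary path}, J. Stat. Phys. 154 (2014).
\bibitem[CTV]{CTV} K. Costello, T. Tao and V. Vu, \emph{Random symmetric matrices are almost surely nonsingular}, Duke Math. J. 135 (2006).
\bibitem[DS]{DS} J. Ding and C. Smart, \emph{Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice}, Invent. Math. 219 (2020).
\bibitem[DK]{DK} H. von Dreifus and A. Klein, \emph{Localization for random Schr\"odinger operators with correlated potentials}, Comm. Math. Phys. 140 (1991).
\bibitem[EK]{EK} A. Elgart and A. Klein, \emph{Ground state energy of trimmed discrete Schr\"odinger operators and localization for trimmed Anderson models}, J. Spectr. Theory 4 (2014).
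\bibitem[ETV]{ETV} A. Elgart, M. Tautenhahn and I. Veseli\'c, \emph{Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method}, Ann. Henri Poincar\'e 12 (2011).
\bibitem[FS]{FS} J. Fr\"ohlich and T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. 88 (1983).
\bibitem[GK]{GK} A. Gorodetski and V. Kleptsyn, \emph{Non-stationary Anderson localization} (2025).
\bibitem[H1]{H1} O. Hurtado, \emph{Localization and unique continuation for non-stationary Schr\"odinger operators on the 2D lattice}, arXiv:2405.10636.
\bibitem[H2]{H2} O. Hurtado, \emph{Localization for non-stationary Anderson models in three dimensions}, arXiv:2603.17810.
\bibitem[Im]{Im} J. Imbrie, \emph{Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder}, Rev. Math. Phys. 33 (2021).
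\bibitem[Ki]{Ki} W. Kirsch, \emph{An invitation to random Schr\"odinger operators}, Panor. Synth\`eses 25, Soc. Math. France (2008).
\bibitem[LLZ]{LLZ} L. Li, S. Liu and L. Zhang, \emph{Localization near the edge for the lattice Anderson--Bernoulli model in general dimension}, arXiv:2609.30209.
\bibitem[LZ]{LZ} L. Li and L. Zhang, \emph{Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle}, Duke Math. J. 171 (2022).
\end{thebibliography}
\end{document}
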